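\documentclass[11pt]{amsart}
\usepackage{amsfonts}
\usepackage{latexsym}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\lra}{\longrightarrow}
\newcommand{\der}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}{Lemma}
\newtheorem{Def}{Definition}
\newtheorem{Cor}{Corollary}[section]

\begin{document}

\title[Continuous solutions of multidimensional conservation laws]
{{\bf Continuous solutions of multidimensional conservation laws}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the smooth fluxes for which every continuous weak solution of a
multidimensional scalar conservation law is an entropy solution. For all other
smooth fluxes we show that H\"older continuous solutions are not unique.
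Entropy is conserved above a critical H\"older exponent, which is strictly
less than $1/4$.
\end{abstract}

\maketitle

\tableofcontents{}

\section{Introduction}

This paper deals with continuous weak solutions of the scalar conservation law
\begin{equation}\label{law}
\der_tu+\dv_xf(u)=0
\end{equation}
in an open set $\Omega\subset\R^{1+n}$, where $f$ is a $C^\infty$ map with
values in $\R^n$. Setting $F(v)=(v,f(v))$, the equation reads $\dv F(u)=0$.
To a smooth function $\eta$ one associates a flux $q_\eta$ with
$q_\eta'=\eta'F'$. Classical solutions obey the {\em chain rule}
\begin{equation}\label{chain}
\dv q_\eta(u)=0\qquad\mbox{for every smooth }\eta\,.
\end{equation}
An {\em entropy solution} is only required to satisfy $\dv q_\eta(u)\leq0$ for
convex $\eta$. By the theorem of S. N. Kruzhkov, \cite{Kru}, a bounded entropy
solution is determined by its initial values.

Shocks violate \eqref{chain}, and one may ask whether continuous solutions can
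do the same. For $n=1$ they cannot. This was proved by C. M. Dafermos,
\cite{Daf}, through the study of characteristics; see also the work of
G. Alberti, S. Bianchini and L. Caravenna, \cite{ABC}, on nonconvex fluxes with
bounded sources. Systems behave differently, as shown by R. M. Chen, A. Vasseur
and C. Yu, \cite{CVY}.

For $n\geq2$, L. Silvestre has shown that continuous {\em entropy} solutions do
not dissipate entropy, \cite{Sil}. If no entropy condition is assumed, then the
commutator estimate of P. Constantin, W. E and E. Titi, \cite{CET}, gives
\eqref{chain} for $u\in C^\alpha$ with $\alpha>1/3$, see \cite{GMS} and
\cite{BGSTW}. This is Onsager's exponent, which is sharp for the Euler
equations by the theorem of P. Isett, \cite{Ise}. To our knowledge, it has
remained open whether continuity suffices for \eqref{law}, and also whether the
H\"older exponent $1/3$ can be lowered. We answer both questions.

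\begin{The}\label{class}
Let $f\in C^\infty(\R,\R^n)$.
\begin{itemize}
\item[(1)] If $f''(v)$ and $f'''(v)$ are linearly dependent for every $v$, then
every continuous weak solution of \eqref{law} satisfies \eqref{chain}.
\item[(2)] If $f''(\bar v)$ and $f'''(\bar v)$ are linearly independent, then
\eqref{law} has infinitely many bounded weak solutions in
$C^{\alpha_0}(\R^{1+n})$ that equal $\bar v$ for $t\leq0$ and are not entropy
solutions. Here $\alpha_0>0$ is an absolute constant.
\end{itemize}
\end{The}

The model case is the multidimensional Burgers equation
\begin{equation}\label{Burg}
\sum_{j=1}^k\frac{\der}{\der s_j}\Big(\frac{w^j}{j!}\Big)=0
\qquad\mbox{in }\R^k,
\end{equation}
which we denote by $({\rm B}_k)$. It has the form \eqref{law}, with $t=s_1$ and
$n=k-1$.

\begin{The}\label{crit}
For every $n\geq2$ there is a number $\alpha_n$, with $0<\alpha_n<1/4$, such
that the following statements hold.
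\begin{itemize}
\item[(1)] If $f\in C^\infty(\R,\R^n)$ and $\alpha>\alpha_n$, then every weak
solution $u\in C^\alpha_{\rm loc}(\Omega)$ of \eqref{law} satisfies
\eqref{chain}.
\item[(2)] The equation $({\rm B}_{n+1})$ has a weak solution in
$C^{\alpha_n}_{\rm loc}(\R^{1+n})$ that is not an entropy solution.
\end{itemize}
The sequence $\alpha_n$ is nondecreasing and eventually constant.
\end{The}

In particular, bounded solutions of class $C^{1/4}$ are determined by their
initial values in every dimension. We do not compute $\alpha_n$. The strict
inequality $\alpha_n<1/4$ comes from compactness, and the lower bound
$\alpha_0$ is very small.

Our starting point is the method used by G. P. Leonardi and V. Magnani,
\cite{LM}, to intersect intrinsic surfaces in the Heisenberg group. They prove
a chain rule for a composition of maps that are not classically differentiable.
To this end they measure increments in anisotropic coordinates, sheared
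according to the value of a solution of the Burgers equation at the base point,
and they draw the missing estimate from Dafermos's theorem. We apply this
scheme to the composition $q_\eta\circ u$.

The sheared coordinates become thin boxes centered at $p$, with edges along the
vectors $F'(u(p)),F''(u(p)),\dots$ A related scaling appears in \cite{Sil}.
Although Dafermos's theorem is false for \eqref{law}, it applies to limits of
$u$ on very thin boxes. A blow-up argument in the manner of L. Simon,
\cite{Sim}, then shows that a $C^\alpha$ solution with $\alpha\leq1/4$ has the
better exponents $\alpha/(1-2\alpha)$ along $F'(u)$ and $\alpha/(1-\alpha)$
along $F''(u)$, see Corollary~\ref{direct}. Theorem~\ref{modulus} continues this
improvement until it meets a nonconstant entire solution of some $({\rm B}_k)$.

The chain rule is established in Theorem~\ref{chainr}. We split the entropy by
levels, as in the kinetic formulation of \cite{LPT}, and we apply the argument
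of \cite{CET} with a different mollifier for each level. At the critical
scaling this leaves a bounded error, which is removed by a second blow-up and
Silvestre's result.

The counterexamples are built in Section~\ref{oscill} by convex integration, in
the tradition of J. Nash, \cite{Nash}, and of C. De Lellis and
L. Sz\'ekelyhidi, \cite{DLS}. The error of an approximate solution consists of
a variance and a third moment. Strongly asymmetric plane waves reduce both by a
fixed factor, in the uniform norm. For $n=2$ and nondegenerate flux, the
construction works for every bounded Lipschitz initial datum.
Subsection~\ref{engel} reads the results in terms of intrinsic graphs.

\section{Basic facts on characteristics}\label{basic}

We write $d=n+1$. Vectors are measured in the maximum norm $|\cdot|$, matrices
in the corresponding operator norm, and $Q$ is the closed unit cube
$\{|s|\leq1\}$. We allow $f$ to be defined only on an open interval $I$
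containing the values of $u$. Throughout, $0<\alpha\leq1$.

\begin{Def}\rm
A continuous function $u:\Omega\lra I$ is {\em ruled at the level $v$} if every
point of $\{u=v\}$ is the midpoint of a nontrivial segment parallel to $F'(v)$
and contained in $\{u=v\}$. It is {\em ruled} if this holds at every level.
\end{Def}

The following statement is contained in \cite{Daf}.

\begin{The}[Dafermos]\label{Dafermos}
Let $n=1$, let $f''\neq0$ on $I$ and let $u$ be a continuous weak solution of
\eqref{law}. Then $u(t,x(t))$ is constant for every $C^1$ solution of
$\dot x=f'(u(t,x))$.
\end{The}

By Peano's theorem such a curve passes through every point, so $u$ is ruled.
In the next lemma, the passage from (3) to (4) and (2) is due to Silvestre,
\cite{Sil}. We include a proof for arbitrary smooth fluxes.

\begin{Lem}\label{equiv}
For a continuous function $u:\Omega\lra I$ the following are equivalent:
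\begin{itemize}
\item[(1)] $u$ is ruled at a dense set of levels,
\item[(2)] $u$ satisfies \eqref{chain},
\item[(3)] $u$ is an entropy solution,
\item[(4)] $u$ is ruled.
\end{itemize}
\end{Lem}
{\sc Proof.}
Assume (1). If $u$ is ruled at the level $v'$, then on a segment parallel to
$F'(v')$ the function $u-v'$ vanishes either identically or nowhere. Letting
such levels increase to an arbitrary $v\in I$, we get
\begin{equation}\label{invar}
u(p)\geq v\quad\Longrightarrow\quad u\big(p+sF'(v)\big)\geq v
\end{equation}
whenever $s\in\R$ and the segment joining the two points lies in $\Omega$.
Hence $F'(v)\cdot\nabla{\bf 1}_{\{u\geq v\}}=0$. Multiplying by $\eta'(v)$ and
integrating in $v$ gives (2). Clearly (2) implies (3) and (4) implies (1).

Assume (3). Let $u(p)=v$ and $S>0$, and suppose that the segment from $p$ to
$p-SF'(v)$ lies in $\Omega$. We claim that $u(p-SF'(v))=v$. Fix a small $\ep>0$
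and let $h=S/m$, with $m$ a large integer. Let $p'$ be a point within distance
$\ep S$ of the segment, with $u(p')=v$, and set
\[
D_r(s)=\{p'-sF'(v)+(0,z):\ |z|\leq\ep s+r\},\qquad 0\leq r,s\leq h\,.
\]
The values $c$ taken by $u$ on the union of these sets form an interval. For
large $m$, independently of $p'$, they all satisfy $|f'(c)-f'(v)|\leq\ep$.
The entropy inequalities for $(u-c)_\pm$ then show that
\[
s\mapsto\int_{D_r(s)}(u-c)_\pm\,dx
\]
is nondecreasing. Take for $c$ the maximum, or the minimum, of $u$ on $D_r(h)$
and let $r\to0$. It follows that $v$ lies between the extreme values of $u$ on
$D_0(h)$, so $u=v$ at some point of $D_0(h)$. Repeating this $m$ times from
$p$, we find a point of $\{u=v\}$ within distance $\ep S$ of $p-SF'(v)$.
The claim follows as $\ep\to0$.

Now let $v'\neq v$ be close to $v$ and let $s>0$ be small. By the claim,
$u-v'$ has no zero between $p$ and $p+sF'(v')$, so it has the sign of $v-v'$
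there. Letting $v'\to v$ from both sides gives $u(p+sF'(v))=v$. This proves
(4). $\Box$

\begin{Lem}\label{Liouville}
A continuous entropy solution of $({\rm B}_k)$ on all of $\R^k$ is constant.
If $k\leq2$, the same holds for continuous weak solutions.
\end{Lem}
{\sc Proof.}
Let $w(p)>v_1>\dots>v_k$. The vectors $F'(v_1),\dots,F'(v_k)$ form a basis, by
Vandermonde's formula. Moving from $p$ along these vectors in this order and
using \eqref{invar}, we get $w\geq v_k$ everywhere. Thus $w\geq w(p)$ for every
$p$. The second assertion is trivial for $k=1$, and for $k=2$ it follows from
Theorem~\ref{Dafermos} and Lemma~\ref{equiv}. $\Box$

\begin{Def}\rm
The flux is {\em nondegenerate} if $F'(v),\dots,F^{(d)}(v)$ form a basis of
$\R^d$ for every $v\in I$.
\end{Def}

\begin{Lem}\label{sections}
Let $u$ be a continuous weak solution of \eqref{law} that violates
\eqref{chain}. Then $f''$ and $f'''$ are linearly independent at some point.
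Moreover, there is a relatively open subset of an affine subspace of dimension
at least three on which $u$, in suitable affine coordinates, solves a
conservation law with nondegenerate flux and violates the chain rule.
\end{Lem}
{\sc Proof.}
Let $r(v)$ be the largest $r$ such that $F'(v),\dots,F^{(r)}(v)$ are
independent. This function is bounded, integer valued and lower semicontinuous,
hence it is locally constant on a dense open set $D$. Let $I'$ be a component
of $D$ and let $r$ be the value taken there. On $I'$ the vector $F^{(r+1)}$
lies in the span $\Pi$ of $F',\dots,F^{(r)}$. Therefore $\Pi$ is constant and
$F(I')$ lies in a translate of $\Pi$.

In the open set $\{u\in I'\}$ the equation thus involves only derivatives along
$\Pi$. Since $u$ is continuous, it holds on each section of this set parallel
to $\Pi$. Choosing $t$ as the first coordinate on $\Pi$, we obtain on each
section a conservation law in $r-1$ space variables with nondegenerate flux.

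If $u$ were ruled on all sections, for all $I'$, then it would be ruled at
every level in $D$, against Lemma~\ref{equiv}. So on some section $u$ is not
ruled and violates the chain rule. The case $r=1$ is clearly impossible, and
$r=2$ is excluded by Theorem~\ref{Dafermos}. Finally, $r\geq3$ implies that
$f''$ and $f'''$ are independent on $I'$. $\Box$

\section{Intrinsic moduli and chain rule}\label{intrinsic}

In this section the flux is nondegenerate and $u:\Omega\lra I$ is a continuous
weak solution of \eqref{law}. For $0\leq k\leq d$, $v\in I$ and $0<a\leq1$ we
define an invertible matrix by
\[
M^k_{v,a}\,s=\sum_{j=1}^d a^{\min\{j-1,k\}}\,s_j\,F^{(j)}(v)\,.
\]
The index $k$ is omitted when it is fixed. The box $M^k_{v,a}Q$ increases with
$a$ and decreases with $k$. For $({\rm B}_2)$, the sets $p+aM^1_{u(p),a}Q$ are,
up to constants, the balls in the sheared coordinates of Theorem~3.1 of
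\cite{LM}.

We record how these matrices depend on $v$. Expand $F^{(j)}(v+ah)$ by Taylor's
formula up to the term in $F^{(d)}(v)$. As $\|M_{v,a}^{-1}\|\leq
Ca^{-\min\{d-1,k\}}$, the remainder contributes $O(a)$ to
$M_{v,a}^{-1}M_{v+ah,a}$. The other terms give a lower triangular matrix with
entries
\[
\frac{h^{i-j}}{(i-j)!}\;a^{(i-1-k)_+-(j-1-k)_+},\qquad i\geq j\,.
\]
Therefore, locally uniformly in $(v,h)\in I\times\R$,
\begin{equation}\label{shear}
M_{v,a}^{-1}M_{v+ah,a}=U(h)+O(a)\qquad\mbox{as }a\to0\,,
\end{equation}
where $U(h)_{ij}=h^{i-j}/(i-j)!$ for $j\leq i\leq k+1$ and the other entries
are those of the identity. In particular, for small $a$,
\begin{equation}\label{compar}
\|M_{v,a}^{-1}M_{v+ah,a}\|\leq2e^{|h|}\,.
\end{equation}
For $v=u(p)$ and $\ell>0$, the {\em rescaled solution} and the
{\em rescaled flux}
\begin{equation}\label{resc}
w(s)=\frac{u(p+\ell M_{v,a}s)-v}{a}\,,\qquad
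G_{v,a}(h)=M_{v,a}^{-1}\,\frac{F(v+ah)-F(v)}{a}
\end{equation}
satisfy $\dv G_{v,a}(w)=0$. The derivative $G'_{v,a}(h)$ is the first column of
\eqref{shear}. Hence, as $a\to0$,
\begin{equation}\label{limflux}
G_{v,a}\to G\ \mbox{ in }C^1_{\rm loc},\qquad
G_j(h)=\left\{\begin{array}{ll}h^j/j!&\mbox{if }j\leq k+1\\
0&\mbox{if }j>k+1,\end{array}\right.
\end{equation}
locally uniformly in $v$.

\begin{Def}\rm
Let $L_k(p,a)$ be the supremum of the numbers $\ell\in(0,1]$ such that the box
$p+\ell M^k_{u(p),a}Q$ lies in $\Omega$ and $|u-u(p)|\leq a$ on it. We say that
$u$ has {\em $k$-order $\gamma$} if for every compact $K\subset\Omega$ there is
$c>0$ such that $L_k(p,a)\geq c\,a^\gamma$ for all $p\in K$ and $0<a\leq1$.
\end{Def}

\begin{Def}\rm
Let $\cN_{k,\alpha}$ be the set of weak solutions $w:\R^k\lra\R$ of
$({\rm B}_k)$ such that $w(0)=0$, $\max_Q|w|=1$ and
\begin{equation}\label{normal}
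|w(s)-w(\tilde s)|\leq64A\,e^{4A}\,|s-\tilde s|^\alpha
\qquad\mbox{for all }A\geq1\mbox{ and }s,\tilde s\in AQ\,.
\end{equation}
\end{Def}

By Lemma~\ref{Liouville}, the sets $\cN_{1,\alpha}$ and $\cN_{2,\alpha}$ are
empty. This is the form in which we use Dafermos's theorem. We set
\[
\gamma_k=\max\Big\{\frac1\alpha-k,\,2\Big\}\quad\mbox{for }0\leq k<d,
\qquad\gamma_d=2\,.
\]
If $u\in C^\alpha_{\rm loc}(\Omega)$, then $u$ clearly has $0$-order $\gamma_0$.

\begin{The}[Improvement of the modulus]\label{modulus}
Let $u\in C^\alpha_{\rm loc}(\Omega)$ have $(k-1)$-order $\gamma_{k-1}$, where
$1\leq k\leq d$. If $u$ does not have $k$-order $\gamma_k$, then
$\alpha<1/(k+1)$ and $\cN_{k,\alpha}\neq\emptyset$.
\end{The}
{\sc Proof.}
Write $\gamma=\gamma_k$, $\gamma'=\gamma_{k-1}$ and $L=L_k$. Since the boxes
decrease with $k$, the solution has $k$-order $\gamma'$. Thus
$\gamma'>\gamma\geq2$, which forces $\gamma'=1/\alpha-k+1>2$. This gives
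$\alpha<1/(k+1)$.

We first select points and scales. Choose an open cube $B$ with compact closure
in $\Omega$ such that $L(p,a)/a^\gamma$ has infimum zero when $p$ ranges in
some compact subset of $B$. Let $\delta(p)=\dist(p,\der B)$. For integers
$\nu\geq1$ we define
\[
\omega_\nu(a)=\min\{a^\gamma,\nu a^{\gamma'}\},\qquad
c_\nu=\inf_{p\in B,\;0<a\leq1}\frac{L(p,a)}{\delta(p)\,\omega_\nu(a)}\,.
\]
Then $c_\nu>0$, because $u$ has $k$-order $\gamma'$, and $c_\nu\to0$ by the
choice of $B$. Pick $p_\nu$ and $a_\nu$ such that
\[
\ell_\nu:=L(p_\nu,a_\nu)\leq2c_\nu\,\delta(p_\nu)\,\omega_\nu(a_\nu)\,.
\]
It follows that $\ell_\nu=o(a_\nu^\gamma)$ and $\ell_\nu=o(\delta(p_\nu))$.
Since $\ell_\nu\geq c\,a_\nu^{\gamma'}$, we also have $a_\nu\to0$. The
definition of $c_\nu$ yields
\begin{equation}\label{allscales}
L(p,ba_\nu)\geq\frac{\ell_\nu}{4}\,\min\{b^\gamma,b^{\gamma'}\}
\qquad\mbox{if }\ |p-p_\nu|\leq\frac{\delta(p_\nu)}2\ \mbox{ and }\
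0<b\leq\frac1{a_\nu}\,.
\end{equation}

Let $v_\nu=u(p_\nu)$ and let $w_\nu$ be the rescaled solution \eqref{resc}
associated with $p_\nu,a_\nu,\ell_\nu$. Fix $A\geq1$. For large $\nu$, the
estimate \eqref{allscales} applies at all points corresponding to $s\in AQ$.
We have $w_\nu(0)=0$, and the maximality of $\ell_\nu$ gives
$\max_Q|w_\nu|=1$. Using \eqref{allscales} with $p=p_\nu$ and $b=4A$, we get
$|w_\nu|\leq4A$ on $AQ$.

Suppose that $k<d$ and that the first $k$ coordinates of $z\in\R^d$ vanish. For
$v\in u(B)$, the vector $\ell_\nu M_{v,a_\nu}z$ has length at most
$C\ell_\nu a_\nu^k|z|=o(a_\nu^{1/\alpha})|z|$. The H\"older continuity of $u$
then gives
\begin{equation}\label{transv}
\big|u(p+\ell_\nu M_{v,a_\nu}z)-u(p)\big|\leq o(a_\nu)\,|z|^\alpha\,,
\end{equation}
uniformly, as long as both points lie in $B$.

Now let $s\neq\tilde s$ belong to $AQ$ and set
$b=(8e^{4A}|\tilde s-s|)^\alpha$. If $b>1$, then
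$|w_\nu(\tilde s)-w_\nu(s)|\leq8Ab$. Assume that $b\leq1$, let $p$ be the point
corresponding to $s$ and let $v=u(p)$. By \eqref{compar} we can write
\[
M_{v_\nu,a_\nu}(\tilde s-s)=M_{v,a_\nu}(y+z),\qquad
|y|,|z|\leq2e^{4A}|\tilde s-s|=\frac{b^{1/\alpha}}4\,,
\]
where $y_j=0$ for $j>k$ and $z_j=0$ for $j\leq k$. In particular, $z=0$ if
$k=d$. Since $1/\alpha+1-k=\gamma'$, we have
\[
\ell_\nu M_{v,a_\nu}y\;\in\;\ell_\nu\,b^{1-k}|y|\,M_{v,ba_\nu}Q
\;\subset\;\frac{\ell_\nu}4\,b^{\gamma'}M_{v,ba_\nu}Q\,.
\]
By \eqref{allscales}, moving from $p$ by this vector changes $u$ by at most
$ba_\nu$. The remaining displacement is controlled by \eqref{transv}. Hence
\[
|w_\nu(\tilde s)-w_\nu(s)|\leq(1+o(1))\,b\,.
\]

A subsequence of $w_\nu$ therefore converges locally uniformly on $\R^d$ to a
function $w$ that satisfies \eqref{normal}, $w(0)=0$ and $\max_Q|w|=1$. By
\eqref{transv}, $w$ depends only on $s_1,\dots,s_k$. By \eqref{limflux}, it
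solves $({\rm B}_k)$. Thus $w\in\cN_{k,\alpha}$. $\Box$

\begin{Cor}[Directional regularity]\label{direct}
Let $d\geq3$ and $u\in C^\alpha_{\rm loc}(\Omega)$, with $\alpha\leq1/4$. Then,
locally uniformly in $p$ and for small $r$,
\begin{eqnarray*}
\big|u\big(p+rF'(u(p))\big)-u(p)\big|&\leq&C\,|r|^{\alpha/(1-2\alpha)},\\
\big|u\big(p+rF''(u(p))\big)-u(p)\big|&\leq&C\,|r|^{\alpha/(1-\alpha)}.
\end{eqnarray*}
\end{Cor}
{\sc Proof.}
Theorem~\ref{modulus}, applied with $k=1$ and $k=2$, shows that $u$ has
$2$-order $1/\alpha-2$. The corresponding boxes extend by $ca^{1/\alpha-2}$
along $F'(u(p))$ and by $ca^{1/\alpha-1}$ along $F''(u(p))$. $\Box$

\begin{The}[Chain rule]\label{chainr}
If $u$ has $k$-order $2$ for some $k$, then $u$ satisfies \eqref{chain}.
\end{The}
{\sc Proof.}
Let $B$ be an open cube with compact closure in $\Omega$. Choose a compact
interval $J\subset I$ containing $u(\overline B)$ in its interior, and $c>0$
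such that $L_k(p,a)\geq11c\,a^2$ in a neighbourhood of $\overline B$. We take
$a$ small and set $\ell=c\,a^2$. Our first aim is to find $m\in L^\infty(B)$
such that
\begin{equation}\label{defect}
\dv q_\eta(u)=\eta''(u)\,m\quad\mbox{in }B,\qquad\mbox{for every smooth }\eta\,.
\end{equation}

Let $\rho$ be a smooth probability density supported in $Q$. For $v\in J$ and
$p\in B$ we set
\begin{eqnarray*}
u^v(p)&=&\int u(p+\ell M_{v,a}s)\,\rho(s)\,ds\,,\\
R^v(p)&=&\int F\big(u(p+\ell M_{v,a}s)\big)\,\rho(s)\,ds-F(u^v(p))\,.
\end{eqnarray*}
These are smooth in $p$, and $\dv\big(F(u^v)+R^v\big)=0$. Fix a smooth function
$\psi$ that equals $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$. Let
$\psi_v(r)=\psi((r-v)/a)$ and $q^v(r)=\int_{v-a}^r\psi_vF'$. Then
\begin{equation}\label{levelwise}
\dv\big(q^v(u^v)+\psi_v(u^v)R^v\big)
=\psi_v'(u^v)\,\nabla u^v\cdot R^v=:m_a(p,v)\,.
\end{equation}

Suppose that $m_a(p,v)\neq0$, so that $|u^v(p)-v|\leq a$. By continuity, the box
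$E=p+\ell M_{v,a}Q$ contains a point $p'$ with $u(p')=u^v(p)$. By
\eqref{compar},
\[
E\subset p'+2\ell M_{v,a}Q\subset p'+4e\,\ell M_{u(p'),a}Q\,.
\]
As $4e<11$, we obtain $|u-v|\leq2a$ on $E$. Differentiating the kernel, and
using \eqref{limflux} for the second estimate, we get
\[
|\nabla u^v(p)\cdot M_{v,a}s|\leq C\,\frac a\ell\,|s|\qquad\mbox{and}\qquad
|M_{v,a}^{-1}R^v(p)|\leq Ca\,.
\]
Since $|\psi_v'|\leq C/a$ and $\ell=c\,a^2$, we have proved that
\[
|m_a(p,v)|\leq\frac Ca\;{\bf 1}_{\{|v-u(p)|\leq2a\}}\,.
\]
The functions $\int_Jm_a(\cdot,v)\,dv$ are thus uniformly bounded. Along a
sequence $a\to0$ they converge weakly$^*$ to some $m$, and then
$\int_J\eta''(v)\,m_a(\cdot,v)\,dv$ converges weakly$^*$ to $\eta''(u)\,m$ for
every $\eta$. The vector field in \eqref{levelwise} converges uniformly to
${\bf 1}_{\{u>v\}}(F(u)-F(v))$. The integral of this field against
$\eta''(v)\,dv$ over $J$ differs from $q_\eta(u)-\eta'(\min J)F(u)$ by a
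constant. This proves \eqref{defect}.

It remains to show that $m=0$. Consider the boxes
$E(p,a)=p+c\,a^2M_{u(p),a}Q$, for $p\in B$ and small $a$. If $E(p',a')$ meets
$E(p,a)$ and $a'\leq a$, then $|u(p)-u(p')|\leq2a$. By \eqref{compar},
$E(p',a')$ lies in a fixed dilate of $E(p,a)$ about its center. Vitali's
covering argument therefore applies to this family, and so does the Lebesgue
differentiation theorem, see Chapter~I of \cite{Ste}.

Let $p$ be a Lebesgue point of $m$ for these boxes, let $v=u(p)$ and let $w_a$
be the rescaled solution \eqref{resc} with $\ell=c\,a^2$. For $b\geq1$, the set
$p+b^2\ell M_{v,a}Q$ is contained in $E(p,ba)$ and fills at least the fraction
$b^{-kd}$ of its volume. Hence, for small $a$, we have $|w_a|\leq b$ on $b^2Q$,
and
\[
m(p+\ell M_{v,a}\,\cdot\,)\to m(p)\qquad\mbox{in }L^1_{\rm loc}(\R^d)\,.
\]
For $b\leq1$ we have $b^kM_{v',a}Q\subset M_{v',ba}Q$. Together with
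\eqref{compar} and the bound on $L_k(\cdot,ba)$, this shows that the functions
$w_a$ are locally equicontinuous. Let $w$ be a locally uniform limit along a
sequence $a\to0$.

We apply \eqref{defect} to the entropy $r\mapsto a\,\eta((r-v)/a)$. In the
rescaled variables it reads
\[
\dv\int_0^{w_a}\eta'(h)\,G'_{v,a}(h)\,dh
=\frac{\ell}{a^2}\;\eta''(w_a)\;m(p+\ell M_{v,a}s)\,.
\]
Passing to the limit,
\[
\dv\int_0^{w}\eta'(h)\,G'(h)\,dh=c\,m(p)\,\eta''(w)\qquad\mbox{in }\R^d.
\]
According to the sign of $m(p)$, either $w(s)$ or $w(-s)$ is a continuous
entropy solution for the flux $G$. By Lemma~\ref{equiv} the left side vanishes,
so $m(p)=0$. $\Box$

\section{Constructing H\"older solutions by oscillation}\label{oscill}

Here $n=2$ and the flux is nondegenerate on $I$. We write
$\Sigma_T=(-T,T)\times\R^2$.

\begin{The}\label{wild}
There is an absolute constant $\alpha_0>0$ with the following property. Let
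$u_0$ be a Lipschitz function on $\R^2$ with values in a compact subset of $I$.
Then, for some $T>0$, there are infinitely many bounded weak solutions
$u\in C^{\alpha_0}(\Sigma_T)$ of \eqref{law} that agree for $t\leq0$ with the
Lipschitz solution having the value $u_0$ at $t=0$. If $u_0$ is constant, one
can take $T=\infty$.
\end{The}

Fix a compact interval $J\subset I$ such that the values of $u_0$ lie in $J$,
at distance at least $\delta>0$ from $\der J$. We use the matrices
$M_{v,a}=M^2_{v,a}$, whose columns are $F'(v)$, $aF''(v)$ and $a^2F'''(v)$.
Notice that the first component of $M_{v,a}s$ is $s_1$. Each
$V\in J\times\R^2$ has a unique expression
\[
V=F(v)+\frac{a^2\sigma}{2}\,F''(v)+\frac{a^3\tau}{6}\,F'''(v)\,,
\]
and we call $(v,\sigma,\tau)$ its {\em $a$-coordinates}. By \eqref{shear}, if
$m$ stays in a bounded set, then the vector
$F(v)+aM_{v,a}(m_1,m_2/2,m_3/6)$ has $a$-coordinates
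\begin{equation}\label{moments}
v'=v+am_1,\qquad\sigma'=m_2-m_1^2+O(a),\qquad
\tau'=m_3-m_1^3-3\sigma'm_1+O(a)\,.
\end{equation}

We now fix some absolute constants. Let $N=28^3$ and choose a smooth
$1$-periodic function $W$ with
\[
\int_0^1W=0,\qquad\int_0^1W^2=1,\qquad W\geq-\frac1{20N}\,.
\]
It suffices to take a narrow nonnegative bump, subtract its mean and normalize.
We set
\[
K=2N\max|W|,\qquad\ep=K^{-2},\qquad\theta=\sqrt{1-\ep^2}\,.
\]

\begin{Def}\rm
A continuous divergence free field $V:\Sigma_T\lra J\times\R^2$ is
{\em $(a,\ell)$-admissible} if its $a$-coordinates satisfy the following
conditions.
\begin{itemize}
\item[(A1)] We have $\big|\sigma-\min\{(t_+/a)^2,1\}\big|\leq\ep^2/10$ and
$|\tau|\leq\ep$, and both left sides vanish for $t\leq a$.
\item[(A2)] If $|s|\leq1$ and both $p$ and $p'=p+\ell M_{v(p),a}s$ lie in
$\Sigma_T$, then
\[
\big|M_{v(p),a}^{-1}\big(V(p')-V(p)\big)\big|\leq a\,|s|\,.
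\]
\end{itemize}
\end{Def}

\begin{Lem}\label{stage}
There are an absolute constant $\beta\in(0,1/2)$ and a number
$\bar a\in(0,1)$, depending on $F$ and $J$, with the following property. Let
$0<\ell\leq a\leq\bar a$ and $\ell<T\leq\infty$. Let $V$ be
$(a,\ell)$-admissible on $\Sigma_T$, with $\dist(v,\der J)\geq a$. Then there
is a $(\theta a,\beta\ell)$-admissible field $V^+$ on $\Sigma_{T-\ell}$ such
that $V^+=V$ for $t\leq0$, $|v^+-v|\leq a$ and
\begin{equation}\label{weak}
\Big|\int(V^+-V)\,\ph\Big|\leq C(F,J)\,\ell\int|\nabla\ph|
\qquad\mbox{for all }\ph\in C_c^\infty(\Sigma_{T-\ell})\,.
\end{equation}
\end{Lem}
{\sc Proof.}
We use a small parameter $\mu$ and a large parameter $\Lambda$. We write
$X\approx Y$ if
\[
|X-Y|\leq C\mu+C(\mu)/\Lambda+C(F,J)\,a\,,
\]
where $C$ is absolute and $C(\mu)$ depends only on $\mu$. Choosing $\mu$,
$\Lambda$ and $\bar a$ in this order, we make all such errors below less than
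$\ep^3$. Thus $\mu$ and $\Lambda$ are absolute constants.

The value of $\sigma$ that we wish to reach, and the amplitude of the
perturbation, are
\[
\sigma^\flat=\min\{(t_+/a)^2,\theta^2\}\qquad\mbox{and}\qquad
b=\sqrt{\sigma-\sigma^\flat}\,.
\]
By (A1), $b$ is well defined and
\begin{equation}\label{ampl}
b^2\leq\tfrac{11}{10}\,\ep^2,\qquad b=0\ \mbox{ for }t\leq\theta a,\qquad
b^2\geq\tfrac9{10}\,\ep^2\ \mbox{ where }\tau\neq0\,.
\end{equation}

{\em Step 1. Partition of unity.} We follow the usual construction for slowly
varying metrics, see Section~1.4 of \cite{Hor}. For $p\in\Sigma_{T-\ell}$ and
$r\leq4\mu$, the box $E(p,r)=p+r\ell M_{v(p),a}Q$ lies in $\Sigma_T$. By (A2),
\eqref{moments} and $\ell\leq a$, on this box we have $|v-v(p)|\leq4\mu a$ and
\begin{equation}\label{frozen}
\sigma\approx\sigma(p),\qquad\tau\approx\tau(p),\qquad
\sigma^\flat\approx\sigma^\flat(p)\,.
\end{equation}
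If two such boxes, centered at $p$ and $p'$, meet, then \eqref{shear} gives
\begin{equation}\label{near}
M_{v(p),a}^{-1}M_{v(p'),a}\approx{\rm Id}\,.
\end{equation}
In particular, this matrix has norm at most $2$.

Take a maximal family of points $p_i\in\Sigma_{T-\ell}$ such that the boxes
$E(p_i,\mu)$ are disjoint. The family is locally finite, and the boxes
$E(p_i,3\mu)$ cover $\Sigma_{T-\ell}$. Let $E_i=E(p_i,4\mu)$. If $E_j$ meets
$E_i$, then $E(p_j,\mu)$ lies in the dilate of $E(p_i,\mu)$ by the factor $14$,
and its volume is at least $1/8$ of that of $E(p_i,\mu)$. So there are at most
$N$ such indices $j$, including $i$. We can therefore assign colours
$c(i)\in\{1,\dots,N\}$ in such a way that distinct boxes $E_i$ of the same
colour are disjoint.

Let $M_i=M_{v(p_i),a}$. On $E_i$ we use the coordinates
$s^i=(\ell M_i)^{-1}(p-p_i)$. Fix a smooth function $0\leq\zeta\leq1$ that
equals $1$ on $3Q$ and has support in the interior of $4Q$. On
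$\Sigma_{T-\ell}$ we define
\[
\chi_i=\zeta(s^i/\mu)\,\Big(\sum_j\zeta(s^j/\mu)^2\Big)^{-1/2}.
\]
Then $\sum\chi_i^2=1$. By \eqref{near}, the first two derivatives of $\chi_i$
with respect to $s^i$ are bounded by $C(\mu)$.

{\em Step 2. The waves.} Let $b_i=\min_{E_i}b$ and $\lambda_i=\Lambda^{c(i)}$.
Let $\iota_i=1$ if $\tau(p_i)\geq0$ and $\iota_i=-1$ otherwise, and set
$\kappa_i=2\ep\iota_i$. Consider the vectors
\[
A_i=\Big(1,\,0,\,\frac{3\sigma^\flat(p_i)-4\ep^2}{6}\Big),\qquad
B_i=\Big(0,\,\frac12,\,\frac{\kappa_i}3\Big),
\]
and let $\xi_i$ be the vector orthogonal to both whose third component is $1$.
All three are bounded by an absolute constant. We define
\[
w_i=\iota_i\,b_i\,\chi_i\,W(\lambda_i\,\xi_i\cdot s^i),\qquad
\bar w_i=\sum_{c(j)<c(i)}w_j,\qquad w=\sum_iw_i\,,
\]
\[
Z_i=w_iA_i+\big(w_i^2-b_i^2\chi_i^2+2w_i\bar w_i\big)B_i\,.
\]
The boxes containing a given point have distinct colours. Hence
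\begin{equation}\label{sums}
\sum_i|w_i|\leq K\ep\qquad\mbox{and}\qquad
\sum_i\big(w_i^2+2w_i\bar w_i\big)=w^2.
\end{equation}

In the coordinates $s=s^i$, the field $Z_i$ is the sum of three terms
$g(s)P(\lambda_i\xi_i\cdot s)\,Y$. Here $Y$ is $A_i$ or $B_i$, the function $P$
is $W$ or $W^2-1$, and $g$ is supported in $E_i$. Since $g$ involves only waves
of lower colour, $|\nabla g|\leq C(\mu)\lambda_i/\Lambda$. As $P$ has mean
zero, it has a periodic primitive $\hat P$. We replace each term by
\[
(\der_3\Psi)\,Y-(Y\cdot\nabla\Psi)\,(0,0,1),\qquad\mbox{where}\quad
\Psi=\lambda_i^{-1}g\,\hat P(\lambda_i\xi_i\cdot s)\,.
\]
This field is divergence free. Because $Y\cdot\xi_i=0$, it differs from the
original term by at most $C(\mu)/\Lambda$. We obtain in this way a field
$\tilde Z_i\approx Z_i$, supported in $E_i$ and divergence free with respect to
$s^i$. Its first derivatives in $s^i$ are bounded in terms of $\mu$ and
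$\Lambda$ only. The field
\[
V^+=V+a\sum_iM_i\tilde Z_i
\]
is then divergence free in $\Sigma_{T-\ell}$. By \eqref{ampl}, $b_i=0$ whenever
$E_i$ meets $\{t\leq\theta a\}$, so $V^+=V$ there. The potentials $\Psi$ are
bounded, and each derivative in $s^i$ is $\ell$ times a derivative along a
column of $M_i$. Integration by parts and the bounded overlap of the $E_i$ give
\eqref{weak}.

{\em Step 3. Condition} (A1). Fix a point $p$, at which all functions are now
evaluated. By \eqref{frozen}, \eqref{near} and \eqref{sums}, we have
$V^+=F(v)+aM_{v,a}(m_1,m_2/2,m_3/6)$, with
\[
m_1\approx w,\qquad m_2\approx\sigma+w^2-b^2=\sigma^\flat+w^2,
\]
\[
m_3\approx\tau+(3\sigma^\flat-4\ep^2)\,w
+2\sum_i\kappa_i\big(w_i^2-b^2\chi_i^2+2w_i\bar w_i\big)\,.
\]
Since $|w|\leq1/K$, we get $|v^+-v|\leq a$, and so $v^+\in J$. By
\eqref{moments}, the other $a$-coordinates of $V^+$ satisfy
$\sigma^+\approx\sigma^\flat$ and $\tau^+\approx\tau^*$, where
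\[
\tau^*=\tau-w^3-4\ep^2w
+2\sum_i\kappa_i\big(w_i^2-b^2\chi_i^2+2w_i\bar w_i\big)\,.
\]
We claim that $|\tau^*|\leq\ep-3\ep^3$. In all cases
\[
|\tau^*-\tau|\leq(K^3+4K^2+4K+8)\,\ep^3\leq\ep/4\,,
\]
which proves the claim if $|\tau|\leq\ep/2$. Let $\tau>\ep/2$, so that
$\tau^*>0$. By \eqref{frozen}, $\iota_i=1$ for every box $E_i$ containing $p$.
The lower bound on $W$ then gives $w\geq-\ep/10$. Using \eqref{sums} and
\eqref{ampl},
\[
\tau^*=\tau-w\,(w-2\ep)^2-4\ep\,b^2
\leq\ep+\tfrac12\,\ep^3-\tfrac{18}5\,\ep^3\leq\ep-3\ep^3.
\]
The case $\tau<-\ep/2$ is symmetric, and the claim follows. Thus
\[
|\sigma^+-\sigma^\flat|\leq\ep^3\leq\theta^2\ep^2/10\qquad\mbox{and}\qquad
|\tau^+|\leq\ep-2\ep^3\leq\theta^3\ep\,.
\]
The $\theta a$-coordinates of $V^+$ are
$(v^+,\theta^{-2}\sigma^+,\theta^{-3}\tau^+)$, and
$\theta^{-2}\sigma^\flat=\min\{(t_+/(\theta a))^2,1\}$. Since $V^+=V$ for
$t\leq\theta a$, condition (A1) holds with $\theta a$ in place of $a$.

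{\em Step 4. Condition} (A2). Let $p$ and
$p'=p+\beta\ell M_{v^+(p),\theta a}s$ lie in $\Sigma_{T-\ell}$, with
$|s|\leq1$. By \eqref{compar}, the matrix $M_{v(p),a}^{-1}M_{v^+(p),\theta a}$
and its inverse are bounded by an absolute constant $C_1$. Hence
$p'=p+\ell M_{v(p),a}s'$ with $|s'|\leq C_1\beta|s|$. If $C_1\beta\leq\mu$, the
segment from $p$ to $p'$ lies in $E(p,\mu)$, and \eqref{near} applies to every
$E_i$ that meets it. From (A2) for $V$ and the bound on the derivatives of the
$\tilde Z_i$ we get
\[
\big|M_{v(p),a}^{-1}\big(V^+(p')-V^+(p)\big)\big|\leq C_2\,a\,|s'|\,,
\]
where $C_2$ depends only on $\mu$ and $\Lambda$. Therefore (A2) holds for
$V^+$, provided that also $C_1^2C_2\beta\leq\theta$. $\Box$

\medskip
\noindent
{\sc Proof of Theorem~\ref{wild}.}
Fix $0<a_0\leq\min\{\bar a,(1-\theta)\delta\}$ and let
$h(t)=\min\{t_+^2,a_0^2\}$. We define $v_0$ by
\[
v_0\Big(t,\;y+tf'(u_0(y))+\frac12\,f'''(u_0(y))\int_0^th\Big)=u_0(y)\,.
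\]
If $T$ is small and $|t|\leq2T$, then the map of $y$ on the left differs from
the identity by a $\frac12$-Lipschitz map. So $v_0$ is well defined and
Lipschitz on $\Sigma_{2T}$. If $u_0$ is constant, we take $T=\infty$. By the
method of characteristics, the Lipschitz field
\[
V_0=F(v_0)+\tfrac12\,h(t)\,F''(v_0)
\]
is divergence free, and $v_0$ solves \eqref{law} for $t<0$. The field $V_0$ is
$(a_0,\ell_0)$-admissible for every small $\ell_0<\min\{a_0,T/2\}$.

Set $a_j=\theta^ja_0$ and $\ell_j=\beta^j\ell_0$. Then $\ell_j\leq a_j$,
$\sum a_j\leq\delta$ and $\sum\ell_j<T$. We can therefore iterate
Lemma~\ref{stage}, obtaining $(a_j,\ell_j)$-admissible fields $V_j$ on
$\Sigma_T$. Their first components $v_j$ converge uniformly to a function $u$,
with $|u-v_j|\leq a_j/(1-\theta)$ and $u=v_0$ for $t\leq0$. By (A1), $V_j$
converges uniformly to $F(u)$. Hence $u$ is a weak solution.

By (A2), $|v_j(p')-v_j(p)|\leq a_j$ whenever $|p'-p|\leq c\,a_j^2\ell_j$, where
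$c>0$ depends on $F$ and $J$. For such points $|u(p')-u(p)|\leq Ca_j$. It
follows that $u\in C^{\alpha_0}(\Sigma_T)$, with
\[
\alpha_0=\frac{\log\theta}{\log(\theta^2\beta)}\,.
\]
Finally, keep $a_0$ fixed and let $\ell_0\to0$. By \eqref{weak}, the
corresponding fields $F(u)$ converge to $V_0$ in the sense of distributions.
None of them equals $V_0$, because $h(t)>0$ for $t>0$. So infinitely many of
these solutions are distinct. $\Box$

\section{Proofs of Theorems~\ref{class} and~\ref{crit} and a remark on
intrinsic graphs}

Part (1) of Theorem~\ref{class} is contained in Lemma~\ref{sections}. For part
(2), we relabel the space variables so that the second and third derivatives of
$(f_1,f_2)$ are independent at $\bar v$. This flux is nondegenerate on an
interval around $\bar v$, and we apply Theorem~\ref{wild} with $u_0=\bar v$.
The resulting functions, taken to be independent of $x_3,\dots,x_n$, solve
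\eqref{law} in $\R^{1+n}$. By Lemma~\ref{equiv}, a continuous entropy solution
is constant on each line $p+\R F'(u(p))$, and every such line meets
$\{t\leq0\}$. So the only entropy solution that can occur among them is the
constant $\bar v$. This proves Theorem~\ref{class}. $\Box$

\medskip

We turn to Theorem~\ref{crit}. Let $\cA_n$ be the set of exponents
$\alpha\in(0,1]$ such that, for some smooth flux in $n$ space variables, some
weak solution of class $C^\alpha_{\rm loc}$ violates \eqref{chain}. This set is
an interval, and it contains $(0,\alpha_0]$ by Theorem~\ref{class}.

Let $\alpha\in\cA_n$. By Lemma~\ref{sections}, there is a
$C^\alpha_{\rm loc}$ solution that violates the chain rule for a nondegenerate
flux, in dimension $d\leq n+1$. It has $0$-order $\gamma_0$. By
Theorem~\ref{chainr}, it does not have $d$-order $\gamma_d=2$. We apply
Theorem~\ref{modulus} to the first $k$ for which the $k$-order $\gamma_k$
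fails. Since $\cN_{1,\alpha}$ and $\cN_{2,\alpha}$ are empty, we obtain
\begin{equation}\label{final}
3\leq k\leq n+1,\qquad\alpha<\frac1{k+1}\leq\frac14\qquad\mbox{and}\qquad
\cN_{k,\alpha}\neq\emptyset\,.
\end{equation}

Conversely, let $k\leq n+1$ and $w\in\cN_{k,\alpha}$. As a function on
$\R^{1+n}$, $w$ is a nonconstant solution of $({\rm B}_{n+1})$ of class
$C^\alpha_{\rm loc}$. By Lemma~\ref{Liouville} it is not an entropy solution.
In particular, $\alpha\in\cA_n$.

We define $\alpha_n=\sup\cA_n$, so that (1) holds. Take exponents
$\alpha^{(i)}\in\cA_n$ converging to $\alpha_n$. After passing to a
subsequence, \eqref{final} provides $w_i\in\cN_{k,\alpha^{(i)}}$ with $k$
independent of $i$. By \eqref{normal} and the Arzel\`a--Ascoli theorem, a
further subsequence converges locally uniformly to an element of
$\cN_{k,\alpha_n}$. This proves (2) and shows that $\alpha_n\in\cA_n$. Hence
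\eqref{final} holds for $\alpha=\alpha_n$, and $\alpha_n<1/4$.

Adding a space variable shows that $\alpha_n\leq\alpha_{n+1}$. The index $k$
given by \eqref{final} for $\alpha=\alpha_n$ satisfies
$k<1/\alpha_n\leq1/\alpha_0$, and $\alpha_n\in\cA_{k-1}$. Thus $\alpha_n$ is
constant for $n\geq1/\alpha_0$. The proof of Theorem~\ref{crit} is complete.
$\Box$

\subsection{Intrinsic graphs in the Engel group}\label{engel}

In the first Heisenberg group, Dafermos's theorem shows that the
characteristics of a continuous distributional solution of the Burgers equation
lift to horizontal curves on its intrinsic graph, see \cite{BSC} and \cite{LM}.
The Engel group is $\R\times\R^3$, with coordinates $(x,s)$ and horizontal
vector fields
\[
X=\der_x\qquad\mbox{and}\qquad
Y=\der_{s_1}+x\,\der_{s_2}+\frac{x^2}2\,\der_{s_3}\,.
\]
The intrinsic graph of $\ph$ in the direction $X$ is the set $\{x=\ph(s)\}$.
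The distributional form of the equation
$\der_{s_1}\ph+\ph\,\der_{s_2}\ph+\frac12\ph^2\der_{s_3}\ph=0$, which says that
the intrinsic gradient vanishes, is exactly $({\rm B}_3)$. Moreover, $\ph$ is
ruled if and only if its graph is a union of open arcs of integral curves of
$Y$.

By Theorem~\ref{crit} and Lemma~\ref{equiv}, the graph of every distributional
solution of class $C^\alpha_{\rm loc}$ with $\alpha>\alpha_2$ is such a union.
There is a solution of class $C^{\alpha_2}_{\rm loc}$ for which this fails.

\begin{thebibliography}{99}

\bibitem{ABC}{\sc G.Alberti, S.Bianchini, L.Caravenna},
{\em Eulerian, Lagrangian and Broad continuous solutions to a balance law with
non-convex flux I}, J. Differential Equations {\bf 261}, 4298-4337, (2016)

\bibitem{BGSTW}{\sc C.Bardos, P.Gwiazda, A.\'Swierczewska-Gwiazda, E.S.Titi,
E.Wiedemann},
{\em On the extension of Onsager's conjecture for general conservation laws},
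J. Nonlinear Sci. {\bf 29}, 501-510, (2019)

\bibitem{BSC}{\sc F.Bigolin, F.Serra Cassano},
{\em Distributional solutions of Burgers' equation and intrinsic regular graphs
in Heisenberg groups}, J. Math. Anal. Appl. {\bf 366}, 561-568, (2010)

\bibitem{CVY}{\sc R.M.Chen, A.F.Vasseur, C.Yu},
{\em Non-uniqueness for continuous solutions to 1D hyperbolic systems},
preprint, (2024)

\bibitem{CET}{\sc P.Constantin, W.E, E.S.Titi},
{\em Onsager's conjecture on the energy conservation for solutions of Euler's
equation}, Comm. Math. Phys. {\bf 165}, 207-209, (1994)

\bibitem{Daf}{\sc C.M.Dafermos},
{\em Continuous solutions for balance laws},
Ric. Mat. {\bf 55}, n.1, 79-91, (2006)

\bibitem{DLS}{\sc C.De Lellis, L.Sz\'ekelyhidi Jr.},
{\em Dissipative continuous Euler flows},
Invent. Math. {\bf 193}, 377-407, (2013)

\bibitem{GMS}{\sc P.Gwiazda, M.Mich\'alek, A.\'Swierczewska-Gwiazda},
{\em A note on weak solutions of conservation laws and energy/entropy
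conservation}, Arch. Ration. Mech. Anal. {\bf 229}, 1223-1238, (2018)

\bibitem{Hor}{\sc L.H\"ormander},
{\em The Analysis of Linear Partial Differential Operators I}, Springer, (1983)

\bibitem{Ise}{\sc P.Isett},
{\em A proof of Onsager's conjecture},
Ann. of Math. {\bf 188}, 871-963, (2018)

\bibitem{Kru}{\sc S.N.Kruzhkov},
{\em First order quasilinear equations in several independent variables},
Math. USSR Sb. {\bf 10}, 217-243, (1970)

\bibitem{LM}{\sc G.P.Leonardi, V.Magnani},
{\em Intersections of intrinsic submanifolds in the Heisenberg group},
J. Math. Anal. Appl. {\bf 378}, 98-108, (2011)

\bibitem{LPT}{\sc P.-L.Lions, B.Perthame, E.Tadmor},
{\em A kinetic formulation of multidimensional scalar conservation laws and
related equations}, J. Amer. Math. Soc. {\bf 7}, 169-191, (1994)

\bibitem{Nash}{\sc J.Nash},
{\em $C^1$ isometric imbeddings}, Ann. of Math. {\bf 60}, 383-396, (1954)

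\bibitem{Sil}{\sc L.Silvestre},
{\em Oscillation properties of scalar conservation laws},
Comm. Pure Appl. Math. {\bf 72}, 1321-1348, (2019)

\bibitem{Sim}{\sc L.Simon},
{\em Schauder estimates by scaling}, Calc. Var. {\bf 5}, 391-407, (1997)

\bibitem{Ste}{\sc E.M.Stein},
{\em Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory
Integrals}, Princeton University Press, (1993)

\end{thebibliography}
\end{document}
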